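\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\T}{\mathbb{T}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}

\begin{document}
\title[Changes of variable and uniform convergence]
{Characterization of changes of variable preserving uniform convergence of Fourier series}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the only homeomorphisms of the circle which preserve the space $U$ of uniformly convergent Fourier series are the rotations and the reflections. This is the analogue for $U$ of the Beurling--Helson theorem, and no regularity is assumed. More generally, a non-affine continuous map which is injective on some set of positive measure turns a suitable uniformly convergent power series into a function whose Fourier series diverges at a point. We also characterize the monotone maps which preserve $U$, and we construct a continuous measure-preserving map which carries every continuous function into $U$.
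\end{abstract}

\maketitle

\section{INTRODUCTION}

Let $\T=\R/\Z$. Two classical spaces of continuous functions on $\T$ are defined by the convergence of Fourier series. The Wiener algebra $A$ consists of the functions whose series converge absolutely. The space $U$ consists of those whose symmetric partial sums $S_Nf$ converge uniformly. Its subspace $U_+$, formed by the functions without negative frequencies, is the space of power series converging uniformly on the closed unit disc.

We identify a continuous map $\varphi:\T\to\T$ with a continuous lift $\varphi:\R\to\R$. We call the map \emph{affine} if $\varphi(t)=mt+b$ with $m\in\Z$. For a space $X$ of functions on $\T$, put $X\circ\varphi=\{f\circ\varphi:f\in X\}$. L\'evy's problem asks for the maps with $A\circ\varphi\subset A$. This paper is about the corresponding problem for uniform convergence: which maps satisfy
\begin{equation}\label{main}
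U\circ\varphi\subset U\,?
\end{equation}

The effect of a change of variable on Fourier series has a long history, for which we refer to the surveys of Kahane \cite{K} and Olevski\u{\i} \cite{Ol}. Tur\'an \cite{T} showed that a M\"obius transformation can destroy the convergence of a power series at a boundary point, and Clunie \cite{Cl} gave an example in the disc algebra. Analytic changes of variable were studied further by Alp\'ar, see \cite{K,Ol}. For the Wiener algebra the theory has recently become quantitative. After work of Lebedev \cite{L1}, Konyagin and Shkredov \cite{KS} and Sanders \cite{Sa}, Ohrysko \cite{Oh} proved Kahane's conjecture that $\|e^{2\pi in\varphi}\|_A=o(\log|n|)$ only for affine $\varphi$. The following two results are the closest to ours.

\medskip
\noindent\textbf{Theorem A} (Beurling and Helson, cf. \cite{BH}).
Let $\varphi:\T\to\T$ be continuous. If $\|e^{2\pi in\varphi}\|_A=O(1)$, then $\varphi$ is affine. Hence $A\circ\varphi\subset A$ if and only if $\varphi$ is affine.

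\medskip
\noindent\textbf{Theorem B} (Lebedev, cf. \cite{L2}).
Let $\varphi:\T\to\T$ be continuous and piecewise linear, but not affine. Then $\|e^{2\pi in\varphi}\|_U\sim\log|n|$ as $|n|\to\infty$. Hence $A\circ\varphi\not\subset U$, and \eqref{main} fails.
\medskip

Both theorems test the inclusion on characters. This test cannot decide \eqref{main}, because Alp\'ar proved that every real analytic map satisfies $A\circ\varphi\subset U$ (see \cite{K,W}, and \cite{Ka} for smooth maps of finite type). To our knowledge, \eqref{main} has been decided only under assumptions of smoothness or piecewise linearity, and it has remained open whether some non-affine homeomorphism satisfies it. Our first theorem answers this question.

\begin{theorem}\label{thU}
Let $\varphi:\T\to\T$ be continuous and injective on some measurable set of positive measure. Then the following statements are equivalent.
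\begin{enumerate}
\item $\varphi$ is affine.
\item $U\circ\varphi\subset U$.
\item $\sup_N|S_N(f\circ\varphi)(x)|<\infty$ for every $f\in U_+$ and every $x\in\T$.
\end{enumerate}
In particular, a homeomorphism of $\T$ satisfies $U\circ\varphi\subset U$ if and only if $\varphi(t)=\pm t+b$.
\end{theorem}

\begin{theorem}\label{thA}
Let $\varphi:\T\to\T$ be continuous. Suppose that $\varphi(t)=\alpha t+b$ on a subset of $\R$ of positive measure, where $\alpha\in\R\setminus\{0\}$. Then $A\circ\varphi\subset U$ if and only if $\varphi$ is affine. If $\varphi$ is not affine, there are $f\in A$ and $x\in\T$ with $\sup_N|S_N(f\circ\varphi)(x)|=\infty$.
\end{theorem}

Without injectivity there is a second way in which \eqref{main} can hold. Let $\Sigma_\varphi\subset\R$ be the set of points having no neighbourhood on which $\varphi$ is constant. A set is called \emph{porous} if, for some $c>0$, every interval $I$ with $|I|\leqslant1$ contains an open interval of length $c|I|$ disjoint from the set.

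\begin{theorem}\label{thC}
Let $\varphi:\T\to\T$ be continuous.
\begin{enumerate}
\item If $\varphi$ is differentiable almost everywhere, then $U\circ\varphi\subset U$ if and only if $\varphi$ is affine or $C(\T)\circ\varphi\subset U$.
\item If $\varphi$ is monotone, then $C(\T)\circ\varphi\subset U$ if and only if $\Sigma_\varphi$ is porous.
\end{enumerate}
Thus a monotone map satisfies $U\circ\varphi\subset U$ if and only if it is affine or $\Sigma_\varphi$ is porous.
\end{theorem}

\begin{theorem}\label{thM}
There is a H\"older continuous map $\varphi:\T\to\T$ of degree one which preserves Lebesgue measure and satisfies $C(\T)\circ\varphi\subset U$.
\end{theorem}

\begin{remark}
Let us compare these statements with the earlier ones. Theorem \ref{thU} covers all homeomorphisms, including singular ones, and it gives divergence at a point, which is more than the failure of uniform convergence. We claim no novelty for the failure of \eqref{main} under non-affine analytic maps. Theorem \ref{thA} extends the non-inclusion in Theorem B from piecewise linear maps to maps which are linear, with non-zero slope, only on a set of positive measure. It does not give a rate of growth.

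Theorem \ref{thM} shows that injectivity in Theorem \ref{thU} cannot be replaced by preservation of measure. It may be compared with the theorem of Kahane and Katznelson \cite{KK} that a compact family in $C(\T)$ can be brought into $U$ by a single homeomorphism. We do not know whether the alternative in Theorem \ref{thC}(1) holds for every continuous map.
\end{remark}

\begin{remark}
Our localization argument resembles the method by which Guo, Wu, Yang and Zhao \cite{GWYZ} decide inclusions between Wiener amalgam spaces and classical spaces. They use a uniform partition of unity to express a global norm through local ones, so that an inclusion reduces to a local Fourier inequality. They then disprove borderline inclusions with sums of blocks which the two norms add up in different ways.

The norm of uniform convergence does not localize with constants independent of the mesh, because the Dirichlet kernel decays slowly. We show that it does so on functions with small Fourier coefficients, and that the local norms then combine in $l_\infty$ (Proposition \ref{loc}). After the change of variable, a partial sum adds the same blocks as in $l_1$. Suitable blocks exist unless the graph of $\varphi$ meets a line over a set of positive measure, and that case is Theorem \ref{thA}. The local inequality comes from a theorem of Vinogradov.
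\end{remark}

We record two consequences.

\begin{corollary}[Sharp regularity]\label{corH}
An absolutely continuous map satisfies $U\circ\varphi\subset U$ if and only if it is affine. For $0<\alpha\leqslant1$, a non-affine $\alpha$-H\"older map with $U\circ\varphi\subset U$ exists if and only if $\alpha<1$.
\end{corollary}

\begin{corollary}[Power series]\label{corB}
Composition with a non-constant finite Blaschke product preserves $U_+$ if and only if the product has the form $cz^m$.
\end{corollary}

Section 2 fixes the notation and collects the known results that we need. The localization argument is in Section 3. Sections 4, 5 and 6 treat the inclusions of $A\circ\varphi$, $U\circ\varphi$ and $C(\T)\circ\varphi$ in $U$, in this order.

\section{PRELIMINARIES}

We write $X\lesssim Y$ for $X\leqslant CY$ with an inessential constant $C$. Lebesgue measure is denoted by $|\cdot|$, and the distance from $t$ to $\Z$ by $\|t\|_{\T}$. We put $e(t)=e^{2\pi it}$ and $e_k(t)=e(kt)$. For a measure $\mu$, we denote its total variation by $\|\mu\|$ and its image under $\varphi$ by $\varphi_*\mu$. An integrable function $F$ is identified with the measure $F\,dt$. We set
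\[
\widehat\mu(k)=\int_{\T}e(-kt)\,d\mu(t),\qquad
S_{a,b}f=\sum_{k=a}^b\widehat f(k)e_k,\qquad S_N=S_{-N,N}.
\]
Thus
\[
S_Nf(x)=\int_{\T}f(x+t)D_N(t)\,dt,\qquad D_N(t)=\frac{\sin(2N+1)\pi t}{\sin\pi t}.
\]

\begin{definition}
The space $V$ consists of all $f\in C(\T)$ such that $S_{a,b}f\to f$ uniformly as $a\to-\infty$ and $b\to\infty$ independently. The Banach spaces $A$, $V$ and $U$ carry the norms
\[
\|f\|_A=\sum_k|\widehat f(k)|,\qquad
\|f\|_V=\sup_{a\leqslant b}\|S_{a,b}f\|_\infty,\qquad
\|f\|_U=\sup_{N\geqslant0}\|S_Nf\|_\infty .
\]
For a measure $\mu$ we put $\|\mu\|_{V^*}=\sup\{|\int f\,d\mu|:\|f\|_V\leqslant1\}$.
\end{definition}

We have $\|f\|_\infty\leqslant\|f\|_U\leqslant\|f\|_V\leqslant\|f\|_A$, and so $\|\mu\|_{V^*}\leqslant\|\mu\|$. Every $f\in V$ can be written as $f_1+\overline{f_2}$ with $f_1,f_2\in U_+$. Complex conjugation and multiplication by $e_k$ are isometries of $V$. Expanding $g\in A$ in its Fourier series, we obtain
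\begin{equation}\label{module}
\|gf\|_V\leqslant\|g\|_A\|f\|_V,\qquad
\|\widehat{gf}\|_\infty\leqslant\|g\|_A\|\widehat f\|_\infty .
\end{equation}

The Cauchy transform $\mathcal C\mu(s)=\lim_{\rho\to1-}\sum_{k\geqslant0}\widehat\mu(k)\rho^ke(ks)$ of a complex measure exists almost everywhere. We quote two theorems about it. The first rests on Carleson's theorem.

\begin{lemma}[Vinogradov, see \cite{V1,V2}]\label{vin}
There is an absolute constant $C$ such that, for every complex measure $\mu$ on $\T$ and every $\lambda>0$,
\[
\lambda\,|\{|\mathcal C\mu|>\lambda\}|\leqslant
C\sup\Big\{\Big|\int\overline f\,d\mu\Big|:f\in U_+,\ \|f\|_U\leqslant1\Big\}.
\]
\end{lemma}

\begin{lemma}[Hru\v{s}\v{c}\"ev and Vinogradov, see \cite{HV} or Chapter 7 of \cite{CMR}]\label{boole}
If $\mu$ is a singular complex measure on $\T$, then $\pi\lambda\,|\{|\mathcal C\mu|>\lambda\}|\to\|\mu\|$ as $\lambda\to\infty$.
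\end{lemma}

They will be used only through the next lemma. Its second part is a dual form of Oberlin's interpolation theorem \cite{Ob}.

\begin{lemma}\label{dual}
There is an absolute constant $C_0\geqslant1$ such that
\begin{enumerate}
\item $\lambda\,|\{|F|>\lambda\}|\leqslant C_0\|F\|_{V^*}$ for all $F\in L_1(\T)$ and $\lambda>0$;
\item $\|\mu\|\leqslant C_0\|\mu\|_{V^*}$ for all singular measures $\mu$.
\end{enumerate}
\end{lemma}
\begin{proof}
On $U_+$ we have $\|f\|_V\leqslant2\|f\|_U$. Hence the supremum in Lemma \ref{vin} is at most $2\|\mu\|_{V^*}$, and (2) follows from Lemma \ref{boole}. For (1), use the identity $F=\mathcal CF+\overline{\mathcal C\overline F}-\widehat F(0)$, valid almost everywhere, together with $|\widehat F(0)|\leqslant\|F\|_{V^*}=\|\overline F\|_{V^*}$.
\end{proof}

For $0<r\leqslant1/2$, let $\Delta_r(t)=\max\{0,1-\|t\|_{\T}/r\}$. Its Fourier coefficients are non-negative, so $\|\Delta_r\|_A=1$. For $0<r<1/4$, put $\chi_r=1-2\Delta_{2r}+\Delta_r$. This function is even and takes values in $[0,1]$. It vanishes for $\|t\|_{\T}\leqslant r$ and equals $1$ for $\|t\|_{\T}\geqslant2r$.

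\begin{lemma}[Truncation of the Dirichlet kernel]\label{trunc}
For $g\in C(\T)$, $x\in\T$, $N\geqslant0$ and $0<r<1/4$,
\[
\Big|\int_{\T}g(x+t)\chi_r(t)D_N(t)\,dt\Big|\leqslant4\sup_{M\geqslant0}|S_Mg(x)|.
\]
\end{lemma}
\begin{proof}
We have $\chi_r(t)=\sum_k\widehat{\chi_r}(k)\cos2\pi kt$ and $\|\chi_r\|_A\leqslant4$. Define $D_M$ by the same formula for all $M\in\Z$. Then $2\cos(2\pi kt)D_N(t)=D_{N+k}(t)+D_{N-k}(t)$ and $D_{-M-1}=-D_M$, which gives the estimate.
\end{proof}

The following criterion is immediate from the uniform boundedness principle and the density of trigonometric polynomials in $C(\T)$.

\begin{lemma}\label{crit}
The inclusion $C(\T)\circ\varphi\subset U$ holds if and only if $e(n\varphi)\in U$ for all $n\in\Z$ and, for some constant $K$,
\begin{equation}\label{Cbound}
\|S_N(f\circ\varphi)\|_\infty\leqslant K\|f\|_\infty\qquad(f\in C(\T),\ N\geqslant0).
\end{equation}
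\end{lemma}

Lastly, we need a local form of Pexider's functional equation. The proof is the usual majority argument of linearity testing, cf. \cite{BLR}.

\begin{lemma}\label{pex}
Let $f,g,h:\R\to\R$ be Borel functions, with $f$ locally bounded. Suppose that $f(x)+g(y)=h(x+y)$ on a subset of $\R^2$ of positive measure. Then there are $a,b\in\R$ such that $f(x)=ax+b$ on a set of positive measure.
\end{lemma}
\begin{proof}
We move a density point to the origin and dilate both variables by the same factor. So we may assume that the equation holds in $[-4,4]^2$ outside a set of measure less than $1/2$. Fix $|u|\leqslant2$. Comparing the equation at $(x+u,y)$ and at $(x,y+u)$, we get
\[
f(x+u)-f(x)=g(y+u)-g(y)
\]
for $(x,y)\in[-2,2]^2$ outside a set of measure less than $1$. Fixing a suitable $y$, we find a number $a(u)$ and a set $X_u$ with $|X_u|<1/4$ such that
\[
f(x+u)-f(x)=a(u)\qquad(x\in[-2,2]\setminus X_u).
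\]
For $|u|,|v|\leqslant1$, some $x\in[-1,1]$ lies outside $X_u\cup X_{u+v}\cup(X_v-u)$. Hence $a(u+v)=a(u)+a(v)$. The function $a(\cdot)$ is bounded, so $a(u)=au$ on $[-1,1]$ for a constant $a$. Thus $f_0(x)=f(x)-ax$ satisfies $f_0(x+u)=f_0(x)$ on a set of pairs $(x,u)$ of positive measure. By Fubini's theorem, $f_0$ is constant on a set of positive measure.
\end{proof}

\section{Estimates by localization and duality}

For an integer $m\geqslant4$, let $\beta_j=\Delta_{1/m}(\cdot-j/m)$, $0\leqslant j<m$. Then
\[
\|\beta_j\|_A=1,\qquad\sum_j\beta_j=1,\qquad\frac12\leqslant\sum_j\beta_j^2\leqslant1 .
\]
The next proposition is our counterpart of the localization principles in \cite[Section 3]{GWYZ}. What matters is that the factor $4$ does not depend on $m$.

\begin{proposition}[Localization principle for uniform convergence]\label{loc}
There is a constant $C(m)$ such that, for all $f_0,\dots,f_{m-1}\in V$,
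\[
\Big\|\sum_j\beta_jf_j\Big\|_V\leqslant4\max_j\|\beta_jf_j\|_V+C(m)\max_j\|\widehat{f_j}\|_\infty .
\]
\end{proposition}
\begin{proof}
Choose $\kappa\in C^\infty(\T)$ with $\kappa(t)=(e(t)-1)^{-1}$ for $\|t\|_{\T}\geqslant1/m$. Fix $y\in\T$ and integers $a\leqslant b$. At most four indices satisfy $\|y-j/m\|_{\T}<2/m$, and for these we use $|S_{a,b}(\beta_jf_j)(y)|\leqslant\|\beta_jf_j\|_V$. For every other index, the support of $\beta_j$ is at distance at least $1/m$ from $y$. Therefore
\[
S_{a,b}(\beta_jf_j)(y)=\int_{\T}(\beta_jf_j)(y-t)\big(e_{b+1}(t)-e_a(t)\big)\kappa(t)\,dt .
\]
Expanding $\kappa$ in its Fourier series and using \eqref{module}, we bound this by $2\|\kappa\|_A\|\widehat{f_j}\|_\infty$. So we may take $C(m)=2m\|\kappa\|_A$.
\end{proof}

We next construct the local blocks. Weak type estimates were used to produce functions with uniformly convergent series by Vinogradov \cite{V1} and Kislyakov \cite{Ki}. Here the blocks must also have small Fourier coefficients. We arrange this by combining the Hahn--Banach theorem with polynomial approximation, as in the transference arguments described by Gowers \cite{Go}.

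\begin{lemma}\label{block}
For every $\epsilon>0$ there is $\delta>0$ with the following property. If $u:\T\to[-1,1]$ is measurable and $\|\widehat u\|_\infty\leqslant\delta$, then there is a real function $f\in V$ such that
\[
\|f\|_V\leqslant4C_0,\qquad\|\widehat f\|_\infty\leqslant\epsilon,\qquad
\int_{\T}fu\geqslant\int_{\T}u^2-\epsilon .
\]
\end{lemma}
\begin{proof}
Let
\[
Q=\sup\Big\{\Big|\int fu\Big|:\ \|f\|_V\leqslant4C_0,\ \|\widehat f\|_\infty\leqslant\epsilon\Big\}.
\]
Then $Q\leqslant4C_0$. It suffices to prove that $\int u^2\leqslant Q+\epsilon/2$. Indeed, we can then take an almost extremal function, multiply it by a unimodular constant and pass to its real part.

Embed $V$ in $V\oplus c_0(\Z)$, equipped with the maximum norm, by $f\mapsto(f/(4C_0),\widehat f/\epsilon)$. The Hahn--Banach theorem gives $\Lambda\in V^*$ and $P\in A$ such that
\[
\int fu=\Lambda(f)+\int fP\quad(f\in V),\qquad4C_0\|\Lambda\|+\epsilon\|P\|_A=Q .
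\]
With $R=4C_0/\epsilon$, it follows that
\[
4C_0\|u-P\|_{V^*}\leqslant Q,\qquad\|P\|_A\leqslant R .
\]
Both inequalities persist if $P$ is replaced by its real part, so we assume that $P$ is real.

Let $\Theta(s)=\max\{-1,\min\{s,1\}\}$. Since $|u|\leqslant1$, we have $|u-\Theta(P)|\leqslant\min\{2,|u-P|\}$. By Lemma \ref{dual}(1),
\begin{equation}\label{b1}
\int(u-\Theta(P))^2\leqslant\int_0^22\lambda\,|\{|u-P|>\lambda\}|\,d\lambda
\leqslant4C_0\|u-P\|_{V^*}\leqslant Q .
\end{equation}
Choose a polynomial $q(s)=\sum_jq_js^j$ with $|q-\Theta|\leqslant\epsilon/8$ on $[-R,R]$. It depends only on $\epsilon$. As $A$ is a Banach algebra, $\|q(P)\|_A\leqslant\sum_j|q_j|R^j$. Hence
\begin{equation}\label{b2}
\Big|\int u\,\Theta(P)\Big|\leqslant\frac\epsilon8+\delta\sum_j|q_j|R^j\leqslant\frac\epsilon4
\end{equation}
if $\delta$ is small enough in terms of $\epsilon$. Finally, $u^2\leqslant(u-\Theta(P))^2+2u\,\Theta(P)$. So \eqref{b1} and \eqref{b2} give $\int u^2\leqslant Q+\epsilon/2$.
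\end{proof}

Gluing the blocks yields a weighted inequality whose constant is independent of the weight.

\begin{proposition}\label{weighted}
Let $0\leqslant w\in L_1(\T)$. Let $u_\nu:\T\to[-1,1]$ be measurable functions with $\|\widehat{u_\nu}\|_\infty\to0$. Then
\[
\limsup_{\nu\to\infty}\Big(\int_{\T}wu_\nu^2-32C_0\|wu_\nu\|_{V^*}\Big)\leqslant0 .
\]
\end{proposition}
\begin{proof}
Both terms are Lipschitz functions of $w\in L_1$, uniformly in $\nu$. So we may assume that $w$ is continuous. Fix $m\geqslant4$, and let $\omega_m$ be the modulus of continuity of $w$ at $1/m$. Below, $o(1)$ refers to $\nu\to\infty$ with $m$ fixed.

By \eqref{module}, $\|\widehat{\beta_ju_\nu}\|_\infty\to0$. Lemma \ref{block}, applied to $\beta_ju_\nu$, gives real functions $f_{j,\nu}$ with
\[
\|f_{j,\nu}\|_V\leqslant4C_0,\qquad\|\widehat{f_{j,\nu}}\|_\infty=o(1),\qquad
\int f_{j,\nu}\beta_ju_\nu\geqslant\int\beta_j^2u_\nu^2-o(1).
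\]
Put $F_\nu=\sum_j\beta_jf_{j,\nu}$. Proposition \ref{loc} and \eqref{module} show that $\|F_\nu\|_V\leqslant16C_0+o(1)$. Since $\|wu_\nu\|_{V^*}\leqslant\|w\|_1$, this gives
\[
\int F_\nu wu_\nu\leqslant16C_0\|wu_\nu\|_{V^*}+o(1).
\]
On the other hand, $|w-w(j/m)|\leqslant\omega_m$ on the support of $\beta_j$. Therefore
\begin{align*}
\int F_\nu wu_\nu
&\geqslant\sum_jw(j/m)\int f_{j,\nu}\beta_ju_\nu-4C_0\omega_m\\
&\geqslant\sum_jw(j/m)\int\beta_j^2u_\nu^2-4C_0\omega_m-o(1)\\
&\geqslant\frac12\int wu_\nu^2-(4C_0+1)\omega_m-o(1).
\end{align*}
Thus the upper limit in the statement is at most $(8C_0+2)\omega_m$. Let $m\to\infty$.
\end{proof}

The last result of this section supplies the functions with small coefficients. The averaging of fourth moments in its proof is taken from Kahane's proof of Theorem A in \cite{K}; see also \cite{L1}.

\begin{proposition}\label{small}
Let $B\subset\R$ be compact and $\psi:B\to\R$ continuous, and let $B$ and $\psi(B)$ have diameter less than $1/2$. Suppose that
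\[
|\{s\in B:\psi(s)=as+b\}|=0\qquad\text{for all }a,b\in\R .
\]
Regard $g_N=1_B\,e(N\psi)$ as a function on $\T$. Then $\liminf_{N\to\infty}\|\widehat{g_N}\|_\infty=0$.
\end{proposition}
\begin{proof}
Let $\Omega=\{(x,y,z)\in B^3:x+y-z\in B\}$, and define on $\Omega$
\[
\Psi(x,y,z)=\psi(x)+\psi(y)-\psi(z)-\psi(x+y-z).
\]
By the bounds on the diameters, the condition defining $\Omega$ is the same in $\R$ as modulo $1$, and $|\Psi|<1$. Parseval's identity for $g_N*g_N$ gives $\sum_k|\widehat{g_N}(k)|^4=\int_\Omega e(N\Psi)$. By dominated convergence,
\[
\lim_{L\to\infty}\frac1L\sum_{N=1}^L\sum_k|\widehat{g_N}(k)|^4=|\{\Psi=0\}| .
\]
It remains to see that the right side is zero. Extend $\psi$ to $\R$ by $\psi(s)=s^2$ for $s\notin B$. The extension still agrees with each function $as+b$ only on a null set. If $|\{\Psi=0\}|>0$, then for some $z$ the equation $\psi(x)+\psi(y)=\psi(z)+\psi(x+y-z)$ holds on a set of pairs $(x,y)$ of positive measure. This contradicts Lemma \ref{pex}.
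\end{proof}

\section{Inclusion relations between $A\circ\varphi$ and $U$}

Here we prove Theorem \ref{thA}. An average of partial sums of the functions $e(n\varphi)$ produces the Hilbert transform of an indicator function, and such a transform cannot be bounded near the essential boundary of the set.

\subsection{Sufficiency}\label{affine}
Let $\varphi(t)=mt+b$ with $m\in\Z$. If $m=0$, then $f\circ\varphi$ is constant. Otherwise $S_N(f\circ\varphi)=(S_{[N/|m|]}f)\circ\varphi$, where $[\cdot]$ is the integer part. In both cases $A\circ\varphi\subset U\circ\varphi\subset U$.

\subsection{Necessity}
For $g\in L_\infty(\R)$ and $0<r<1/4$, put
\[
H_rg(x)=\int_{r<|t|<1/2}g(x+t)\,\frac{dt}t .
\]
This is a continuous function of $x$. For a measurable set $Z\subset\R$, let $\partial_*Z$ be the set of points having no neighbourhood on which $1_Z$ is almost everywhere constant. This set is closed, and $1_Z$ is almost everywhere constant on each open interval disjoint from it.

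\begin{lemma}\label{hilb}
Let $Z\subset\R$ be measurable, and let $J$ be an open interval which meets $\partial_*Z$. Then
\[
\sup_{x\in J\cap\partial_*Z}\ \sup_{0<r<1/4}|H_r1_Z(x)|=\infty .
\]
\end{lemma}
\begin{proof}
Suppose that the supremum is $K<\infty$. Take $x_0\in J\cap\partial_*Z$ and $0<\rho<1/4$ with $[x_0-2\rho,x_0+2\rho]\subset J$.

Let $|y-x_0|<\rho$ and $y\notin\partial_*Z$. Let $x$ be a point of $\partial_*Z$ nearest to $y$, and put $d=|x-y|$. Then $d<\rho$ and $x\in J$. Since $1_Z$ is almost everywhere constant on $(y-d,y+d)$, we have $H_r1_Z(y)=H_d1_Z(y)$ for $r<d$. The kernel of $H_d$ has total variation $4/d$, so $|H_d1_Z(y)-H_d1_Z(x)|\leqslant4$. Together with the assumption on the points of $\partial_*Z$, this gives
\[
\limsup_{r\to0}|H_r1_Z(y)|\leqslant K+4\qquad\text{for all }|y-x_0|<\rho .
\]

Consider
\[
G(z)=\int_{Z\cap[x_0-1,x_0+1]}\frac{dt}{t-z},\qquad\operatorname{Im}z>0 .
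\]
This function belongs to the Hardy space $H^2$, so it is the Poisson integral of its boundary values. At almost every $y$ with $|y-x_0|<\rho$, these have imaginary part $\pi1_Z(y)$ and real part $\lim_{r\to0}H_r1_Z(y)+O(1)$. Hence $G$ is bounded on the upper half of the disc $|z-x_0|<\rho/2$.

On that half-disc, $e^G$ is bounded and bounded away from zero. Its boundary values on the diameter are real almost everywhere. By the reflection principle, $e^G$ extends analytically to the disc. The extension is real and has no zeros on the diameter, so its sign is constant there. But it is negative almost everywhere on $Z$ and positive almost everywhere off $Z$. This contradicts $x_0\in\partial_*Z$.
\end{proof}

\begin{proposition}\label{line}
Let $\varphi$ satisfy the hypothesis of Theorem \ref{thA}. If
\[
k(x):=\sup_{n\in\Z}\ \sup_{N\geqslant0}|S_N(e(n\varphi))(x)|<\infty\qquad\text{for every }x,
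\]
then $\varphi$ is affine.
\end{proposition}
\begin{proof}
Replacing $\varphi$ by $-\varphi$ if necessary, we assume $\alpha>0$. Put $\theta(t)=\varphi(t)-\alpha t-b$ and
\[
Z=\{t\in\R:\theta(t)\in\Z\},\qquad Z_x=\{t\in\R:\theta(t)+2\alpha(t-x)\in\Z\}.
\]
The set $Z$ is closed and has positive measure. If $Z=\R$, then $\theta$ is constant and $\varphi$ is affine. Suppose that $Z\neq\R$. Then $\partial_*Z$ is not empty.

Let $n\geqslant1$ and $N=[n\alpha]$. For $0<|t|\leqslant1/2$ we have $D_N(t)=\sin(2\pi n\alpha t)/(\pi t)+O(1)$, and hence
\[
e(n\alpha t)D_N(t)=\frac{e(2n\alpha t)-1}{2\pi it}+O(1).
\]
Also, $e(n\varphi(x+t))$ equals $e(n\theta(x+t))e(n\alpha t)$ times a unimodular factor independent of $t$. We apply Lemma \ref{trunc} to $e(n\varphi)$ and replace $\chi_r$ by the indicator of $\{|t|>r\}$, at a cost of $O(1)$. This gives
\[
\Big|\int_{r<|t|<1/2}\Big(e\big(n\theta(x+t)\big)-e\big(n(\theta(x+t)+2\alpha t)\big)\Big)\frac{dt}t\Big|\lesssim1+k(x)
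\]
with an absolute constant. Average over $1\leqslant n\leqslant L$ and let $L\to\infty$. Dominated convergence yields
\begin{equation}\label{avg}
|H_r(1_Z-1_{Z_x})(x)|\lesssim1+k(x)\qquad(x\in\R,\ 0<r<1/4).
\end{equation}

\medskip
\textbf{(i). The set $\partial_*Z$ has an isolated point $x$.}
Near $x$, we have $1_Z=1$ almost everywhere on one side of $x$ and $1_Z=0$ almost everywhere on the other. Since $\alpha\neq0$, the set $Z\cap Z_x$ is countable. So, almost everywhere near $x$, the function $1_Z-1_{Z_x}$ equals $1$ on the first side and is non-positive on the second. The kernel $1/t$ is odd, so the two sides cannot cancel. The left side of \eqref{avg} is therefore at least $\log(1/r)-O(1)$ as $r\to0$, a contradiction.

\medskip
\textbf{(ii). The set $\partial_*Z$ is perfect.}
The function $k$ is finite and lower semicontinuous. By Baire's theorem, it is bounded on $J\cap\partial_*Z$ for some open interval $J$ meeting $\partial_*Z$. The sets $Z_x$ and $Z_{x'}$ are disjoint unless $2\alpha(x-x')\in\Z$. Hence $|Z_x|=0$ for all but countably many $x$. Since $\partial_*Z$ is perfect, the points with $|Z_x|=0$ are dense in $J\cap\partial_*Z$. At these points \eqref{avg} bounds $H_r1_Z(x)$ uniformly in $x$ and $r$. By continuity, the same bound holds on all of $J\cap\partial_*Z$. This contradicts Lemma \ref{hilb}.
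\end{proof}

\textbf{Necessity for $A\circ\varphi\subset U$:}
If $\varphi$ is not affine, Proposition \ref{line} gives a point $x$ with $k(x)=\infty$. Since $\|e_n\|_A=1$, the uniform boundedness principle provides $f\in A$ with $\sup_N|S_N(f\circ\varphi)(x)|=\infty$. This completes the proof of Theorem \ref{thA}.

\section{Inclusion relations between $U\circ\varphi$ and $U$}

We now prove Theorem \ref{thU} and Theorem \ref{thC}(1).

\subsection{Sufficiency}
Affine maps preserve $U$ by Subsection \ref{affine}. This gives $(1)\Rightarrow(2)$ in Theorem \ref{thU}, and $(2)\Rightarrow(3)$ is clear. Since $U\subset C(\T)$, it also gives the sufficiency in Theorem \ref{thC}(1).

\subsection{Necessity}
For $x\in\T$, define
\[
K_\varphi(x)=\sup\{|S_N(f\circ\varphi)(x)|:N\geqslant0,\ \|f\|_V\leqslant1\}.
\]

\begin{proposition}\label{noline}
Let $\varphi:\T\to\T$ be continuous. Let $E\subset\R$ be a compact set of positive measure on which $\varphi$ is injective, and let $E$ and $\varphi(E)$ have diameter less than $1/2$. Suppose that
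\[
|\{t\in E:\varphi(t)=\alpha t+b\}|=0\qquad\text{for all }\alpha,b\in\R .
\]
Then $K_\varphi(x)=\infty$ for some $x\in E$.
\end{proposition}
\begin{proof}
We identify $E$ and $\varphi(E)$ with their images in $\T$. If $\varphi_*(1_E\,dt)$ is not absolutely continuous, then $E$ has a compact subset of positive measure with null image, and we replace $E$ by that subset. So we may assume that either $|\varphi(E)|=0$ or $\varphi_*(1_E\,dt)$ is absolutely continuous.

Let $x\in E$ be a density point of $E$. For $x<t<x+1$, put
\[
W_r(t)=\frac{\chi_r(t-x)}{\sin\pi(t-x)},\qquad v_N(t)=\sin\big((2N+1)\pi(t-x)\big),
\]
and extend both functions periodically. Then $W_r$ is bounded and non-negative, and $W_r(t)v_N(t)=\chi_r(t-x)D_N(t-x)$. Let $\mu_{r,N}=\varphi_*(1_EW_rv_N\,dt)$. Lemma \ref{trunc} gives
\begin{equation}\label{upper}
\|\mu_{r,N}\|_{V^*}\leqslant4K_\varphi(x)+\int_{\T\setminus E}W_r .
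\end{equation}
We claim that, for every $0<r<1/4$,
\begin{equation}\label{lower}
\frac12\int_EW_r=\lim_{N\to\infty}\int_EW_rv_N^2\leqslant32C_0\sup_N\|\mu_{r,N}\|_{V^*}.
\end{equation}
The equality follows from the Riemann--Lebesgue lemma. For the inequality we distinguish the two cases.

\medskip
\textbf{(i). For $|\varphi(E)|=0$:}
The measure $\mu_{r,N}$ is singular. As $\varphi$ is injective on $E$, Lemma \ref{dual}(2) gives
\[
\int_EW_rv_N^2\leqslant\int_EW_r|v_N|=\|\mu_{r,N}\|\leqslant C_0\|\mu_{r,N}\|_{V^*}.
\]

\medskip
\textbf{(ii). For absolutely continuous $\varphi_*(1_E\,dt)$:}
Let $B=\varphi(E)$, and let $\psi:B\to E$ be the inverse of $\varphi|_E$, which is continuous. Write $\varphi_*(1_EW_r\,dt)=w\,ds$ with $0\leqslant w\in L_1(\T)$. Put $u_N=v_N\circ\psi$ on $B$ and $u_N=0$ elsewhere. Then
\begin{equation}\label{transport}
\mu_{r,N}=wu_N\,ds,\qquad\int wu_N^2=\int_EW_rv_N^2 .
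\end{equation}

Suppose that $\psi(s)=as+b$ on a set $B'$ of positive measure. Then $a\neq0$ by injectivity, and $\varphi(t)=(t-b)/a$ on the set $aB'+b\subset E$, contrary to the hypothesis. So Proposition \ref{small} applies. It gives $N_\nu\to\infty$ such that $g_N=1_Be(N\psi)$ satisfies $\|\widehat{g_{N_\nu}}\|_\infty\to0$.

We have $u_N=\operatorname{Im}(e(-Nx)\zeta g_N)$ almost everywhere, with a unimodular measurable function $\zeta$ independent of $N$. By \eqref{module}, every trigonometric polynomial $P$ satisfies
\[
\|\widehat{u_N}\|_\infty\leqslant\|\zeta-P\|_1+\|P\|_A\|\widehat{g_N}\|_\infty .
\]
Hence $\|\widehat{u_{N_\nu}}\|_\infty\to0$. Now \eqref{lower} follows from \eqref{transport} and Proposition \ref{weighted}.

\medskip
Combining \eqref{upper} and \eqref{lower}, we obtain
\[
\int_{\T}W_r\lesssim K_\varphi(x)+\int_{\T\setminus E}W_r
\]
with an absolute constant. As $r\to0$, the left side is at least a constant times $\log(1/r)$. Since $x$ is a density point of $E$,
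\[
\int_{\T\setminus E}W_r\lesssim\sum_{1\leqslant j\leqslant\log_2(1/r)}2^j\,\big|[x-2^{-j},x+2^{-j}]\setminus E\big|=o(\log(1/r)).
\]
Therefore $K_\varphi(x)=\infty$.
\end{proof}

\textbf{Necessity in Theorem \ref{thU}:}
Assume (3). The operators $S_N$ commute with complex conjugation, and $V=U_++\overline{U_+}$. So (3) holds for all $f\in V$. By the uniform boundedness principle, $K_\varphi(x)<\infty$ for every $x$.

By inner regularity and subdivision, there is a compact set $E\subset\R$ of positive measure on which $\varphi$ is injective, such that $E$ and $\varphi(E)$ have diameter less than $1/2$. Proposition \ref{noline} shows that $\varphi(t)=\alpha t+b$ on a subset of $E$ of positive measure, for some $\alpha,b\in\R$. Injectivity forces $\alpha\neq0$. Since $\|e_n\|_V=1$, we have $k(x)\leqslant K_\varphi(x)<\infty$ for every $x$. By Proposition \ref{line}, $\varphi$ is affine. This proves Theorem \ref{thU}.

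\medskip
\textbf{Necessity in Theorem \ref{thC}(1):}
Let $\varphi$ be non-affine and differentiable almost everywhere, and let $U\circ\varphi\subset U$. We first show that
\begin{equation}\label{zero}
\varphi'=0\quad\text{almost everywhere}.
\end{equation}
Otherwise one of the closed sets
\[
\{t:|\varphi(t+h)-\varphi(t)|\geqslant|h|/j\ \text{ for all }|h|\leqslant1/j\},\qquad j=1,2,\dots,
\]
has positive measure. On its intersection with any sufficiently short interval, $\varphi$ is injective as a map into $\T$. This contradicts Theorem \ref{thU}.

The image of the set where a function has derivative zero is a null set. By \eqref{zero}, the measures $\varphi_*(D_N(t-x)\,dt)$ are therefore singular. The closed graph theorem shows that $f\mapsto f\circ\varphi$ is bounded on $U$. Hence these measures are bounded in $V^*$, uniformly in $N$ and $x$. By Lemma \ref{dual}(2), their total variations are bounded, which is \eqref{Cbound}. Also $e(n\varphi)\in U$ for all $n$. Lemma \ref{crit} now gives $C(\T)\circ\varphi\subset U$.

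\section{Inclusion relations between $C(\T)\circ\varphi$ and $U$}

The first two subsections prove Theorem \ref{thC}(2), and the third proves Theorem \ref{thM}. Throughout, $N\geqslant1$ and $h=1/(2N+1)$, so that $D_N(t)=\sin(\pi t/h)/\sin\pi t$.

\subsection{Sufficiency}
This part is an application of the classical argument behind Lebesgue's convergence test. Let $\varphi$ be monotone and let $\Sigma_\varphi$ be porous with constant $c$. Fix an integer $q\geqslant3/c$. If an interval of length at most $1$ is cut into $q$ equal closed parts, one of them misses $\Sigma_\varphi$. By iteration, for $|I|\leqslant1$ the set $\Sigma_\varphi\cap I$ is covered by $(q-1)^j$ intervals of length $q^{-j}|I|$. Put $\eta=1-\log(q-1)/\log q>0$. Choosing $j$ so that $q^{-j}\rho$ is comparable to $h$, we obtain
\begin{equation}\label{por}
\big|\{|t|\leqslant\rho:[x+t,x+t+h]\cap\Sigma_\varphi\neq\emptyset\}\big|\lesssim\rho\,(h/\rho)^\eta\qquad(h\leqslant\rho\leqslant1).
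\end{equation}

Let $g=f\circ\varphi$ with $\|f\|_\infty\leqslant1$. Put $\kappa(t)=1/\sin\pi t$ for $h\leqslant|t|\leqslant1/2$, and $\kappa(t)=0$ elsewhere on $\R$. The substitution $t\mapsto t+h$ changes the sign of $\sin(\pi t/h)$. Hence
\[
S_Ng(x)=O(1)+\frac12\int_{\R}\big(g(x+t)\kappa(t)-g(x+t+h)\kappa(t+h)\big)\sin(\pi t/h)\,dt .
\]
The variation of $\kappa$ is $O(1/h)$, so $\|\kappa(\cdot+h)-\kappa\|_1\lesssim1$. Thus
\[
|S_Ng(x)|\lesssim1+\int_{h\leqslant|t|\leqslant1/2}\frac{|g(x+t+h)-g(x+t)|}{|t|}\,dt .
\]
The integrand vanishes unless $[x+t,x+t+h]$ meets $\Sigma_\varphi$. By \eqref{por} with $\rho=2^jh$, the integral is at most a constant times $\sum_j2^{-j\eta}$. This proves \eqref{Cbound}. Each $e(n\varphi)$ is continuous and of bounded variation, so it lies in $U$. Lemma \ref{crit} gives $C(\T)\circ\varphi\subset U$.

\subsection{Necessity}
Let $\varphi$ be monotone with $C(\T)\circ\varphi\subset U$. Then \eqref{Cbound} holds, and by dominated convergence it extends to indicator functions of compact sets. Fix $0<d<1/2$ such that the oscillation of $\varphi$ on every interval of length $2d$ is less than $1$.

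Suppose that $\Sigma_\varphi$ is not porous, and let $L$ be large. There is an interval $I$ with $|I|\leqslant1$ in which every open subinterval of length $\delta=d|I|/L$ meets $\Sigma_\varphi$. Let $x$ be the left endpoint of $I$, and choose $N$ with $4\delta\leqslant h\leqslant8\delta$. For the integers $j\geqslant1$ with $8(2j+1)\leqslant L$, consider
\[
I_j=x+[2jh,(2j+1)h]\subset I\cap[x,x+d].
\]
Let $G$ be the union of the closed middle halves of these intervals. Let $f$ be the indicator function of $\varphi(G)\subset\T$.

Suppose that $|t-x|\leqslant d$ and $f(\varphi(t))=1$. By the choice of $d$, we have $\varphi(t)=\varphi(t')$ in $\R$ for some $t'\in G$. By monotonicity, $\varphi$ is constant between $t$ and $t'$. Since $[t'-\delta,t'+\delta]\subset I$, this forces $|t-t'|\leqslant\delta\leqslant h/4$. So $t$ lies in some $I_j$, where $D_N(t-x)\geqslant0$. For $d<|t-x|\leqslant1/2$ we have $|D_N(t-x)|\leqslant1/(2d)$. Therefore
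\[
S_N(f\circ\varphi)(x)\geqslant\int_GD_N(t-x)\,dt-\frac1{2d}
\geqslant\sum_j\frac1{2\sqrt2\,\pi(2j+1)}-\frac1{2d}.
\]
The right side tends to infinity with $L$, contrary to \eqref{Cbound}. This proves Theorem \ref{thC}(2). The last assertion of that theorem follows because monotone functions are differentiable almost everywhere.

\subsection{A measure-preserving map}
For $p\in[1/3,2/3]$, put $p_0=p$, $p_1=1-p$, $y_0=0$, $y_1=p$, and $r_v=p_v/3\in[1/9,2/9]$ for $v\in\{0,1\}$. We select $p$ by the counting argument of Erd\H{o}s \cite{E} and Kahane \cite{K2}. Solomyak \cite{So} used this argument for self-similar measures with several ratios.

\begin{lemma}\label{EK}
Let $\epsilon=10^{-4}$. There are $p\in[1/3,2/3]$, $\tau>0$ and $M_0$ with the following property. Let $M\geqslant M_0$, $v_1,\dots,v_M\in\{0,1\}$ and $z_0\in[1,9]$, and put $z_j=z_{j-1}/r_{v_j}$. Then the set $T=\{0\leqslant j\leqslant M:\|z_j\|_{\T}\geqslant\epsilon\}$ has at least $\tau M$ elements.
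\end{lemma}
\begin{proof}
Fix the word $v_1\dots v_M$, and compare the sequences produced by two pairs $(p,z_0)$ and $(p',z_0')$. Suppose that $|z_{j-1}-z_{j-1}'|\leqslant\eta$ and $|z_j-z_j'|\leqslant\eta$. Then the ratios $z_j/z_{j-1}$ and $z_j'/z_{j-1}'$ differ by at most $10\eta/z_{j-1}$. The derivative of $1/r_v$ with respect to $p$ has absolute value between $27/4$ and $27$. Hence
\begin{equation}\label{prop}
|p-p'|\leqslant\frac{2\eta}{z_{j-1}},\qquad
|z_{j+1}-z_{j+1}'|\leqslant27|p-p'|z_j+9\eta\leqslant500\eta,
\end{equation}
where the second estimate applies if $j<M$.

Let $k_j$ be an integer nearest to $z_j$. Fix also the set $T$, and assume $\#T<\tau M$. There are at most $9\cdot81$ choices for $(k_0,k_1)$. Given $k_{j-1}$ and $k_j$, estimate \eqref{prop} with $\eta=1$ leaves at most $502$ choices for $k_{j+1}$. If none of $j-1$, $j$, $j+1$ belongs to $T$, we may take $\eta=2\epsilon$. Then $k_{j+1}$ is determined, because $1002\epsilon<1$. So at most $729\cdot502^{3\tau M}$ sequences $(k_j)$ occur. By \eqref{prop} with $j=M$, each of them confines $p$ to an interval of length $2\cdot4^{1-M}$.

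Summing over words and sets $T$, we see that the parameters $p$ for which the conclusion fails at length $M$ have outer measure at most a constant times
\[
2^M\,4^{-M}\,502^{3\tau M}\sum_{i<\tau M}\binom{M+1}i .
\]
For small $\tau$ this is $O((3/4)^M)$. The sum over $M\geqslant M_0$ is then less than $1/3$ if $M_0$ is large, so a suitable $p$ exists.
\end{proof}

\textbf{Proof of Theorem \ref{thM}:}
Take $p$ from Lemma \ref{EK}. Consider the continuous maps $\varphi:[0,1]\to[0,1]$ which fix $0$ and $1$ and preserve Lebesgue measure. They form a complete metric space under the uniform distance. For $v\in\{0,1\}$ and $t\in[0,1]$, define
\[
\mathcal T\varphi(y_v+r_vt)=\mathcal T\varphi(y_v+r_v(2-t))=\mathcal T\varphi(y_v+r_v(2+t))=y_v+p_v\varphi(t).
\]
The operator $\mathcal T$ maps this space into itself and is a contraction with ratio at most $2/3$. Let $\varphi$ be its fixed point, extended by $\varphi(t+1)=\varphi(t)+1$. This is a measure-preserving map of $\T$ of degree one.

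Call the intervals $[k,k+1]$, $k\in\Z$, basic of generation $0$. The equation $\mathcal T\varphi=\varphi$ divides every basic interval into six basic intervals of the next generation. On each of them $\varphi$ is a copy of $\varphi|_{[0,1]}$ under affine changes of the argument and of the value. In generation $j$, the lengths are at least $9^{-j}$ and the oscillations of $\varphi$ are at most $(2/3)^j$. Hence $\varphi$ is H\"older continuous, and $e(n\varphi)\in U$ for all $n$. By Lemma \ref{crit}, it remains to prove \eqref{Cbound}.

For $\xi\in\R$, let
\[
\Phi(\xi)=\sup\Big\{\Big|\int_0^1f(\varphi(t))e(\xi t)\,dt\Big|:f\in C[0,1],\ \|f\|_\infty\leqslant1\Big\}.
\]
This function is even and at most $1$. With $f_v(s)=f(y_v+p_vs)$, the integral equals
\[
\sum_{v=0}^1r_ve(\xi y_v)\int_0^1f_v(\varphi(t))\Big(\big(1+e(2r_v\xi)\big)e(r_v\xi t)+e(2r_v\xi)e(-r_v\xi t)\Big)dt .
\]
Consequently,
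\[
\Phi(\xi)\leqslant\sum_{v=0}^1p_v\,\gamma(2r_v\xi)\,\Phi(r_v\xi),\qquad\gamma(z)=\frac{1+2|\cos\pi z|}3\leqslant1 .
\]
Let $2\xi>9$. Apply this inequality repeatedly, to every term $\Phi(\xi')$ with $2\xi'>9$, and bound the remaining values of $\Phi$ by $1$. We find that $\Phi(\xi)$ is at most a convex combination of products $\gamma(z_0)\cdots\gamma(z_{M-1})$. Here $(z_j)$ is a sequence as in Lemma \ref{EK} with $z_M=2\xi$, so that $9^{M+1}\geqslant2\xi$. For large $\xi$, each product is at most $\gamma(\epsilon)^{\tau M-1}$, and $\gamma(\epsilon)<1$. Thus there is $0<\sigma<1$ such that $\Phi(\xi)\lesssim|\xi|^{-\sigma}$ for all $\xi\neq0$.

Now let $g=f\circ\varphi$, where $f\in C(\T)$ and $\|f\|_\infty\leqslant1$. For every basic interval $J$,
\begin{equation}\label{decay}
\Big|\int_Jg(t)e(\xi t)\,dt\Big|\leqslant|J|\,\Phi(|J|\xi)\lesssim|J|^{1-\sigma}|\xi|^{-\sigma}.
\end{equation}
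A closed interval $I$ with $|I|<1$ is, up to its endpoints, the union of the maximal basic intervals that it contains. The parent of each of these has length at most $9|I|$ and has an endpoint of $I$ in its interior. The parents belonging to one endpoint are nested, and their lengths decrease geometrically. Summing \eqref{decay}, we get $|\int_Ig(t)e(\xi t)\,dt|\lesssim|I|^{1-\sigma}|\xi|^{-\sigma}$.

In particular, $G(t)=\int_0^tg(x+u)\sin(\pi u/h)\,du$ satisfies $|G(t)|\lesssim|t|^{1-\sigma}h^\sigma$ for $|t|\leqslant1/2$. The range $|t|<h$ contributes $O(1)$ to $S_Ng(x)$. Integrating by parts on the remaining range, we obtain
\[
|S_Ng(x)|\lesssim1+\Big|\int_{h\leqslant|t|\leqslant1/2}\frac{G'(t)}{\sin\pi t}\,dt\Big|
\lesssim1+h^\sigma\int_h^{1/2}t^{-1-\sigma}\,dt\lesssim1 .
\]
This is \eqref{Cbound}, and Theorem \ref{thM} is proved.

\begin{remark}
An absolutely continuous map satisfying \eqref{zero} is constant. This gives the first assertion of Corollary \ref{corH}, and with it the case $\alpha=1$. For $\alpha<1$, take the Cantor function of the symmetric Cantor set with ratio $2^{-1/\alpha}$, extended by $\varphi(t+1)=\varphi(t)+1$. It is monotone and $\alpha$-H\"older, and $\Sigma_\varphi$ is porous, so Theorem \ref{thC} applies. Corollary \ref{corB} follows from Theorem \ref{thU}, since a non-constant finite Blaschke product is locally injective on the unit circle.
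\end{remark}

\end{document}
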